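\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\stat}[2]{\bigskip\noindent #1.- \textit{#2}\bigskip}
\begin{document}

\title{Polynomial decay rate in the Bunimovich stadium\\ with an arbitrarily small damping region}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main result}

We study a damped wave in a bounded domain where some rays never meet the damping. The energy then has no uniform decay rate \cite{BLR}, and without information on the rays only a logarithmic rate holds for smooth data \cite{Le}. K.~D. Phung \cite{P} asked which domains and damping regions give a polynomial rate. After the work of Z. Liu and B. Rao \cite{LR} on the square, he obtained such a rate in a domain with two parallel faces. N. Burq and M. Hitrik \cite{BH} treated planar partially rectangular domains, whose main example is the Bunimovich stadium. N. Anantharaman and M. L\'eautaud \cite{AL} then deduced the energy decay $1/t$ in the stadium from the control theorem of N. Burq and M. Zworski \cite{BZ}.

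In the stadium, these results require every ray that enters the two half-discs to meet the damping. The chaotic part of the flow is thus removed by hypothesis, and only rays bouncing between the flat sides are trapped. Large chaotic trapped sets have been handled for smooth, uniformly hyperbolic flows in dimension two \cite{BD,DJ,DJN,Va}. The flow in the stadium is neither smooth nor uniformly hyperbolic.

Here we prove that the rate $1/t$ persists, up to a logarithm, when the damping is reduced to two arbitrarily small patches and the half-discs are not damped at all. To our knowledge, no rate better than logarithmic was known for such a damping. We first fix the geometry and the equations.

\subsection{The geometry}

Let $a>0$ be arbitrary and let
\[
\Omega=\{x\in\R^2:\ \dist(x,[-a,a]\times\{0\})<1\}.
\]
The boundary consists of two flat sides and two half-circles. Its curvature jumps at the four \emph{junctions} $(\pm a,\pm1)$. Choose any point $p^\pm=(c^\pm,\pm1)$ on each flat side and any $r>0$, and put
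\[
\omega=\Omega\cap\big(B(p^+,r)\cup B(p^-,r)\big).
\]
After shrinking $\omega$ we may assume that $r<1$ and $|c^\pm|+r<a$.

The letters $c,C$ stand for positive constants which may depend on $\Omega$ and $\omega$. We write $A\approx B$ if $cB\le A\le CB$, and $\|\cdot\|$ is the $L^2$ norm.

\subsection{The equations}

Let $\alpha\in L^\infty(\Omega)$ be non-negative and bounded below on $\omega$ by a positive constant. We consider
\begin{equation}
\left\{\begin{array}{ll}
\partial_t^2w-\Delta w+\alpha(x)\partial_tw=0&\text{in }\Omega\times\R_+,\\
w=0&\text{on }\partial\Omega\times\R_+,\\
(w,\partial_tw)(\cdot,0)=(w_0,w_1)&\text{in }\Omega,
\end{array}\right.\tag{1.1}
\end{equation}
with energy $\mathcal E(w,t)=\|\partial_tw(\cdot,t)\|^2+\|\nabla w(\cdot,t)\|^2$.

\subsection{The rays}

Rays move along straight lines and are reflected at $\partial\Omega$. The flow is ergodic \cite{B,CM}, so almost every ray meets any given open set. The rays that glide along the boundary meet $\omega$.

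Two families remain trapped. The first consists of the vertical rays in the rectangle which miss $\omega$; they are known to carry quasimodes and, in suitable stadia, eigenfunctions \cite{BH,LZ}. The second consists of hyperbolic rays going back and forth between the half-discs. For small $r$ it contains any given compact invariant set of such rays that avoids $p^\pm$. Its rays may pass through the junctions, even periodically.

\subsection{Main result}

\stat{Theorem}{There exists $C>0$ such that for all $(w_0,w_1)\in (H^2\cap H_0^1)(\Omega)\times H_0^1(\Omega)$ and $t\ge2$, the solution of $(1.1)$ satisfies
\begin{equation}
\mathcal E(w,t)\le C\,\frac{(\log t)^2}{t}\,\|(w_0,w_1)\|^2_{H^2\times H^1}.\tag{1.2}
\end{equation}}

If $\alpha$ vanishes on a vertical band of the rectangle, no rate faster than $t^{-2}$ is possible \cite{BH}, so the decay is truly polynomial. The estimate (1.2) also holds in the cylinder $\Omega\times(0,1)$ damped on $\omega\times(0,1)$. This is a domain with two parallel faces as in \cite{P}, but it is damped near two segments only. We do not treat damping regions that stay away from a flat side, and we do not claim that the rate in (1.2) is sharp.

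We deduce (1.2) from a resolvent inequality, proved by contradiction. As in \cite{BD,DJ,DJN}, the guiding idea is that an unobserved wave of wavelength $h$ has holes in both the stable and the unstable direction, which an uncertainty principle forbids. The junctions prevent us from using the long-time calculus of those papers. We show instead that the phase space density of the wave is the law of a stationary random sequence, which follows the billiard up to errors of mean size $\sqrt h$. (For transport distances in semiclassical analysis, see \cite{GP}.) We then magnify the wave at scale $\sqrt h$ around a typical point. The limit is a nonzero distribution on $\R$ with infinitely many long gaps and a spectral gap, which contradicts a theorem of Beurling.

Section 2 contains the resolvent inequality and Section 3 the proof of the Theorem. Two lemmas on functions of one variable are left to the Appendixes.

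\section{Resolvent inequality}

\stat{Theorem 2}{There exists $C>0$ such that for all $\lambda\ge2$ and $u\in (H^2\cap H_0^1)(\Omega)$,
\[
\|u\|+\|\partial_1u\|\le C\log\lambda\,\|(\Delta+\lambda^2)u\|+C\lambda\sqrt{\log\lambda}\,\|u\|_{L^2(\omega)}.
\]}

In particular, a normalized eigenfunction with $\|\partial_1u\|\ge c\lambda$ has mass at least $c'/\log\lambda$ in $\omega$.

By Poincar\'e's inequality it is enough to bound $\|\partial_1u\|$. For bounded $\lambda$ this follows from compactness and unique continuation. So if Theorem 2 fails, there are a sequence $h=1/\lambda\to0$ and functions $u=u_h$ with
\begin{equation}
(h^2\Delta+1)u=hf,\quad \|h\partial_1u\|\approx1,\quad \|f\|+\|u\|^2_{L^2(\omega)}=o(1/|\log h|).\tag{2.1}
\end{equation}
Note that we only know $\|u\|\le C/h$. We extend $u$ and $f$ by zero, put $\eps=\sqrt h$, and pass to subsequences freely.

\subsection{The multipliers}

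For a smooth real function $m(x_1)$ and the outer normal $n$, integration by parts gives
\begin{align}
2\int m'|h\partial_1u|^2={}&\int_{\partial\Omega}m\,n_1|h\partial_nu|^2+\frac{h^2}2\int m'''|u|^2\notag\\
&-\operatorname{Re}\int f\,(2mh\partial_1\bar u+hm'\bar u).\tag{2.2}
\end{align}
Similar multipliers are used in \cite{BHW,CD}. Let $I=\{|x_1-c^+|<r/4\}$. Take $m=x_1-a-1$ to the right of $I$ and $m=x_1+a+1$ to its left. Then $mn_1\le0$, and hence
\begin{equation}
\|u\|_{L^2(I)}+\|h\partial_1u\|_{L^2(I)}\ge c.\tag{2.3}
\end{equation}

The choice $m=x_1$ bounds $\int_{\partial\Omega}|n_1||h\partial_nu|^2$. Let $\chi(x_1)$ be smooth and supported in $|x_1|>a$. Then $(h^2\Delta+1)(\chi u)=O(h)$ in $L^2$, and $h\partial_n(\chi u)$ is bounded in $L^2(\partial\Omega)$. The analogue of (2.2) for $\chi u$ and the multiplier $x_2\partial_2$ bounds $\|h\partial_2(\chi u)\|$. The equation then bounds $\|\chi u\|$.

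Moreover, $\|\beta(hD_1)u\|$ is bounded whenever $\beta$ is bounded and vanishes near $0$. Therefore
\begin{equation}
u\text{ is bounded in }L^2\text{ microlocally away from }\{|x_1|\le a,\ \xi_1=0\}.\tag{2.4}
\end{equation}

\subsection{The return map}

Reflect $\Omega$ repeatedly in its flat sides. We get the band $|x_1|<a$ with a column of half-discs on each side, and rays cross the band along straight lines. Let $\Sigma$ be the set of oriented lines which are not vertical and contain no flat side, modulo these reflections. It is a surface. We give it a Riemannian metric and the measure $d\rho=d\theta\,dp$, where $\theta$ is the direction and $p$ the signed distance to the origin. Points near $\rho$ are written $\rho+z$, with $z$ a tangent vector.

A line $\rho$ enters a half-disc, is reflected there finitely many times, at least once away from the junctions, and returns along a line $T\rho$. Since $\partial\Omega$ is $C^1$ and the reflections are transversal, $T$ is a homeomorphism of $\Sigma$. It preserves $d\rho$.

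Let $S$ be the set of lines for which this passage meets a junction. On each component of $\Sigma\setminus S$, the map $T$ is a \emph{branch}: it reflects the line $k\ge1$ times in a given unit circle. Branches extend smoothly past $S$, and only finitely many occur on a compact set. Thus $T$ is locally Lipschitz.

We recall the defocusing mechanism \cite{B,W} in a convenient form. The \emph{foot} of a half-disc on a line is the projection of its center. Suppose that a line of direction $e$ meets the closed diameters of two half-discs, with centers $o$ behind and $o'$ ahead. Then $(o'-o)\cdot e\ge2a|e_1|$. By a partition of unity, we can choose smoothly on each line a \emph{base point} strictly after all such feet behind and strictly before all such feet ahead.

We describe a tangent vector by its transversal displacement $y$ at the base point and its angle $\sigma$. These coordinates are defined up to a common sign, which will play no role. Put
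\[
P(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad R(q)=\begin{pmatrix}1&0\\q&1\end{pmatrix}.
\]
Let $\gamma$ be the cosine of the angle of incidence on the circle. The passage from one foot to the next has matrix $P(\gamma)R(-2/\gamma)P(\gamma)=-R(2/\gamma)$. So the derivative of a branch is, up to sign,
\[
A(\rho)=P(t')R(2k/\gamma)P(t),\qquad t,t'>0.
\]
On a compact set, all entries of $A$ lie in $[c,C]$ and the first one is at least some $\Lambda>1$. All entries of a product of such matrices are comparable to its norm. Hence, for orbits in a compact set, $J_n(\rho)=\|A(T^{n-1}\rho)\cdots A(\rho)\|$ satisfies
\begin{equation}
c\Lambda^n\le J_n\le C^n,\qquad J_{m+n}(\rho)\approx J_m(\rho)J_n(T^m\rho).\tag{2.5}
\end{equation}
The same holds for products along arbitrary sequences in that set.

Call a vector \emph{positive} if $y\sigma>0$ and \emph{negative} if $y\sigma<0$. The products preserve positive vectors and expand them by a factor $\approx J_n$. Their inverses do the same for negative vectors.

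The set $S$ is a locally finite union of compact smooth arcs. On each arc, the line obtained after some $j\ge0$ reflections passes through a junction at distance $\gamma$ beyond its foot. The tangent to the arc is annihilated by the first row of $P(\gamma)R(2j/\gamma)P(t)$, which has positive entries. Together with time reversal, this shows that
\begin{equation}
S\text{ has negative tangents, and }T(S)\text{ has positive tangents}.\tag{2.6}
\end{equation}
A \emph{positive curve} is a nonconstant Lipschitz curve whose velocity lies in one half of a fixed cone $C^{-1}\le\sigma/y\le C$, where $C$ is large.

Let $O_s$ be the set of lines passing at distance less than $s$ from an image of $p^+$ or $p^-$. It contains all almost vertical lines and all lines close to a flat side. Therefore $\G=\Sigma\setminus O_{r/4}$ is compact. Fix a compact neighborhood $\K_0$ of $\G\cup T^{-1}\G$, and a compact neighborhood $\K$ of $\K_0\cup T\K_0$ that is invariant under reversal of lines. With $\delta_0>0$ small compared with the margins between all these sets, put
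\[
d(\rho)=\min\big(\delta_0,\ \dist(\rho,S\cup(\Sigma\setminus\K_0))\big).
\]
We say that $x\in\Sigma$ is \emph{$(\ell,n)$-clear} if $T^jx\in\G$ and $d(T^jx)\ge\ell J_j(x)$ for $0\le j<n$.

\stat{Lemma 1}{There is $c_1>0$ with the following property. If $x$ is $(\ell,n)$-clear and
\[
\dist(x_0,x)+\sum_{j<n}\Lambda^{-j}\dist(x_{j+1},Tx_j)\le c_1\ell,
\]
then $\dist(x_j,T^jx)\le\frac12\ell J_j(x)$ and $\|A(x_{j-1})\cdots A(x_0)\|\approx J_j(x)$ for $j\le n$.}

Proof.- As long as the first bound holds, $x_j$ and $T^jx$ lie in a ball that misses $S$. Their offsets then satisfy
\[
z_{j+1}=\tilde A_jz_j+O(\dist(x_{j+1},Tx_j)).
\]
The entries of $\tilde A_j$ and of $A(x_j)$ equal those of $A(T^jx)$ up to factors $1+O(\ell J_j)$. Since $\sum_{j<n}\ell J_j\le C\delta_0$, the corresponding products are comparable. By (2.5), $|z_{j+1}|\le Cc_1\ell J_{j+1}$, which closes the induction. $\square$

\subsection{The marked rays}

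The first lemma uses a volume argument in the manner of \cite{SC}.

\stat{Lemma 2}{For every positive curve $\Gamma$, some $T^j\Gamma$ with $j\ge0$ meets $O_{r/2}$.}

Proof.- Suppose not, and fix a large $j_0$. By (2.6), only finitely many points of $\Gamma$ reach $S$ before time $j_0$. Choose compact subarcs, of total length $|\Gamma|/2$, which avoid these points and the endpoints. For small $\delta$, their $\delta$-neighborhood has measure at least $c\delta|\Gamma|$.

Remove from it the points $x$ such that, for some $j$, we have $T^jx\in\G$ and $d(T^jx)<C_1\delta\Lambda^{-j}$. For small $\delta$ this requires $j\ge j_0$, so the measure removed is at most $CC_1\delta\Lambda^{-j_0}$. A set of positive measure remains.

Let $x$ belong to this set, and suppose that $T^jx\in\G$ for $j<n$. Take a smooth curve with negative tangents through $T^nx$. Follow its preimage under $T^n$ from $x$, in both directions, up to length $C\delta$. As long as no image meets $S$, the $j$-th image has negative tangents and length at most $C'\delta\Lambda^{-j}$. So if $C_1>C'$, no image ever meets $S$.

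The preimage therefore crosses $\Gamma$. Hence $T^nx$ is within $C'\delta$ of $T^n\Gamma$, and so lies in $\G$. By induction the orbit of $x$ never meets $O_{r/4}$, which contradicts ergodicity. $\square$

\bigskip
Let $0<\eta<1$ and $N\ge1$. We say that $x$ is \emph{$(\ell,\eta,N)$-marked} if it is $(\eta\ell,n)$-clear for some $n$ such that
\begin{itemize}
\item[(a)] $T^nx\in O_{r/2}$, or
\item[(b)] $n\ge N$ and $d(T^{n-N}x)\le\eta^{-1}\ell J_{n-N}(x)$.
\end{itemize}
We shall see that the wave has little mass near marked points. We first show that such points are plentiful.

Let $v=(1,1)$. For $\rho\in\G$, let $n$ be the largest integer for which $\rho$ is $(C_2\eps,n)$-clear, where $C_2$ is a large constant. Put $\Theta(\rho)=\eps J_n(\rho)$. This quantity is bounded.

\stat{Lemma 3}{Let $\rho_h\in\G$ be such that $\Theta(\rho_h)$ converges. Then there is $\eta>0$ such that, for every $N$ and all small $h$, the segment $\{\rho_h+\eps tv:|t|\le1\}$ contains an $(\eps,\eta,N)$-marked point.}

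Proof.- If $T^j\rho_h\in O_{r/2}$ for some $j\le n$, then $\rho_h$ itself is marked. Otherwise $d(T^n\rho_h)<C_2\Theta$. By Lemma 1, all points of the segment are $(c\eps,n)$-clear, and its image $\Gamma_h$ under $T^n$ is a positive curve with speed $\approx\Theta$.

Suppose first that $\lim\Theta>0$. Every subsequence has a further subsequence along which $\Gamma_h$ tends to a positive curve $\Gamma$. Let $m$ be the first time at which $T^m\Gamma$ meets the open set $O_{r/2}$. Some point of $\Gamma$ enters $O_{r/2}$ at time $m$ without meeting $S$ earlier. The nearby points of $\Gamma_h$ come from points satisfying (a), with $\eta$ independent of $h$. As the subsequence was arbitrary, a single $\eta$ works for all small $h$.

Suppose now that $\Theta\to0$, and fix $N$. The constant $\eta$ will depend only on $\Omega$ and $\omega$, so we may assume that $\Gamma_h$ tends to a point $\zeta$. Put $\zeta_j=T^j\zeta$. Let $m$ be the smaller of $N$ and the first time at which $\zeta_j\in O_{r/2}$. It suffices to find an $(\eta\eps,n+m)$-clear point on the segment, because such a point satisfies (a) or (b).

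Fix a small $c_0$. If, for all $j<m$, the distance from $T^j\Gamma_h$ to $S$ is at least $c_0$ times its length, then any point will do. Otherwise consider the first $j$ for which this fails. Let $l$ be the length of $T^j\Gamma_h$, and let $x_*\in S$ be within $c_0l$ of a point $x'$ of this curve. For small $h$, the point $x_*$ lies on an arc of $S$ through $\zeta_j$. We select a subarc of $T^j\Gamma_h$ as follows.
\begin{itemize}
\item If $\dist(x_*,\zeta_j)\le\sqrt{c_0}\,l$, take a subarc of length $l/4$ at distance $\approx l$ from $x'$. The offsets of its points from $\zeta_j$ are positive and have size $\approx l$.
\item Otherwise, take a subarc of length $c_0l$ containing $x'$. By (2.6), the offset of $Tx_*$ from $\zeta_{j+1}$ is uniformly positive and has size at least $c\sqrt{c_0}\,l$. The image of the subarc lies within $Cc_0l$ of $Tx_*$.
\end{itemize}
By (2.6), the subarc contains a point $x$ with $d(x)\ge cc_0l$. Let $z_i$ be the offset of $T^ix$ from $\zeta_{j+i}$. In both cases $z_1$ is uniformly positive and $|z_1|\ge cc_0l$.

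By continuity, the branch used at $T^ix$ sends $\zeta_{j+i}$ to $\zeta_{j+i+1}$. Hence
\[
z_{i+1}=\pm A(T^ix)z_i+o(|z_i|).
\]
Thus $z_i$ stays uniformly positive and $|z_i|\ge cc_0lJ_i(x)$, with $c$ independent of $N$ once $h$ is small. Near $\zeta_{j+i}$, the set $S$ is either empty or made of arcs through $\zeta_{j+i}$ with negative tangents. So $d(T^ix)\ge c|z_i|$ for $j+i<m$, as required. $\square$

\subsection{The wave packets}

For a unit vector $e$ of angle $\theta$ and a window $K\in\mathcal S(\R^2)$, set
\[
W_K[\phi](x,e)=\eps^{-3/2}\int\phi(x')e^{-ie\cdot x'/h}K\Big(\frac{e\cdot(x'-x)}\eps,\frac{e^\perp\cdot(x'-x)}\eps\Big)dx'.
\]
Let $\N\phi$ be the supremum of $|W_K[\phi]|$ over all $K$ with $\|(1+|\cdot|^2-\Delta)^{N_0}K\|\le1$, where $N_0$ is large and fixed. Then
\begin{equation}
h^{-1}\iint(\N\phi)^2\,dx\,d\theta\le C\|\phi\|^2.\tag{2.7}
\end{equation}
For a single $K$ this follows from Plancherel's formula, since
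\begin{equation}
\eps^{-1}\int\big|\widehat K\big(\eps(h^{-1}-e\cdot\xi),-\eps e^\perp\cdot\xi\big)\big|^2d\theta\tag{2.8}
\end{equation}
is bounded in terms of a Schwartz norm of $K$. The supremum is handled by expanding $K$ in Hermite functions.

The function $\N\phi$ changes by a bounded factor when $(x,e)$ moves by $O(\eps)$. The part of $\phi$ that is microlocally away from $(x,e)$ contributes only a high power of $h$ times $\|\phi\|$.

Let $\tilde u$ be the sum of the copies of $u$ obtained by odd reflections; only boundedly many copies will matter. It solves the equation in (2.1) in the band. The \emph{section} is the line $x_1=c^+$.

For $\rho\in\K$, let $B[u](\rho)^2$ be the integral of $(\N u)^2$, summed over the copies, along the ray from the section to its next crossing of the section. Define $B[f]$ likewise, and put $B=B[u]+B[f]$. By (2.4) and (2.7),
\begin{equation}
h^{-1}\int_\K B[u]^2d\rho\le C,\qquad h^{-1}\int_\K B[f]^2d\rho\le C\|f\|^2.\tag{2.9}
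\end{equation}

Consider one straight segment of the ray. Write $x=te+pe^\perp$, and let $K$ have compact support. We apply $W_K$ to $\tilde u$ in the band, and to the relevant single copy of $u$ near an end of the segment on the boundary. With $\psi=-h\partial_nu$ we have $(h^2\Delta+1)u=hf+h\psi\delta_{\partial\Omega}$ in $\R^2$. Consequently
\begin{equation}
(2i\partial_t+h\Delta)W_K=W_K[f]+W_K[\psi\delta_{\partial\Omega}],\qquad h\Delta W_K=W_{\Delta K}.\tag{2.10}
\end{equation}
The boundary term vanishes except within $O(\eps)$ of the ends. On the rest of the segment, $W_K$ and $\partial_tW_K$ are $O(B)$ in $L^2(dt)$, and so
\begin{equation}
|W_K(t)|\le C_KB,\qquad|W_K(t)-W_K(t')|\le C_K|t-t'|^{1/2}B.\tag{2.11}
\end{equation}
Here $C_K$ is a Schwartz norm of $K$.

Fix real even functions $k_0,g_0\in C_0^\infty(-1,1)$ with $\int k_0=1$ and $\|g_0\|=1$. At an end on the boundary, put
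\[
b_g=\eps^{-1/2}\int\psi(x')e^{-ie\cdot x'/h}g(y)\,ds(x'),\qquad y=(e^\perp\cdot x'-p)/\eps,
\]
where the integral is taken near that end. Integrating (2.10) across the end gives
\begin{equation}
b_g=\pm2iW_{k_0\otimes g}+O(\eps^{1/2}B),\tag{2.12}
\end{equation}
with $W$ evaluated at distance $C\eps$ inside. In particular $|b_g|\le C\|g\|_{C^{N_1}}B$ for some fixed $N_1$, for all $g$ supported in a given compact set.

For $W=W_{k_0\otimes g_0}$, equation (2.10) yields, away from the ends,
\[
\partial_t|W|^2+h\operatorname{div}\operatorname{Im}(\overline W\nabla W)=\operatorname{Im}(\overline W\,W[f]).
\]
Multiply by a compactly supported function $q(\theta,p)$ of the line, and integrate between two curves that cross the lines transversally. By (2.9) and (2.11), the values of $h^{-1}\int q|W|^2d\rho$ on the two curves differ by at most
\begin{equation}
C\eps\sup|\nabla q|+C(\eps+\|f\|)\sup|q|.\tag{2.13}
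\end{equation}

Let $W(\rho)$ be the value of $W$ at the section. We define on $\K$ the measure
\[
\mu_h=h^{-1}|W(\rho)|^2d\rho .
\]

\stat{Lemma 4}{We have $\mu_h(\K)\approx1$ and $\mu_h(O_{3r/4})=o(1/|\log h|)$.}

Proof.- The upper bound follows from (2.9) and (2.11).

Consider, at distance less than $r/2$ from the section, a line which meets an image of $\omega$; this includes the vertical lines. By interior propagation \cite[Theorem E.47]{DZ}, the $L^2$ norm of $\tilde u$ microlocally near such a line is $O(\|u\|_{L^2(\omega)}+\|f\|+h^\infty)$. The second assertion follows from (2.7) and from (2.11) on a short segment.

Suppose that $\mu_h(\K)\to0$. Let $\chi(x,\xi)$ be a cutoff supported in $|x_1-c^+|<r/2$, over lines interior to $\K$. By (2.13) we have $h^{-1}\iint|\chi W|^2dx\,d\theta\to0$. Put $\phi=\chi(x,hD)\tilde u$. Since $W[\phi]=\chi W+O(\eps\N\tilde u)$, also $h^{-1}\iint|W[\phi]|^2dx\,d\theta\to0$.

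Now $(h^2\Delta+1)\phi=O(h)$ in $L^2$. So all but $o(1)$ of the mass of $\widehat\phi$ lies in $|\,|h\xi|-1|\le h^{3/4}$, where (2.8) tends to $2\pi$. Hence $\phi\to0$ in $L^2$. Together with the propagation estimate above and ellipticity off $|\xi|=1$, this contradicts (2.3). $\square$

\bigskip
We multiply $u$ by a factor $\approx1$ so that $\mu_h$ is a probability measure.

\subsection{The key estimate}

Choose $M=M_h$ with $M/|\log h|\to\infty$, $M\le|\log h|^2$ and $M\|f\|\le1$. Consider the pseudo-distance
\[
D(\rho,\rho')=\min\Big(M,\ \frac{\dist(\rho,\rho')}\eps,\ \frac{d(\rho)+d(\rho')}\eps\Big).
\]

\stat{Proposition 5}{There is a stationary random sequence $(X_j)_{j\in\mathbb Z}$, with each $X_j$ of law $\mu_h$, such that $D_j=D(X_j,T^{-1}X_{j+1})$ satisfies $\mathbb E\,D_j\le C$ uniformly in $h$.}

Proof.- It suffices to find the law of $(X_0,X_1)$ and take the associated Markov chain. By Kantorovich--Rubinstein duality \cite[Theorem 1.14]{Vi}, we must show that
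\begin{equation}
\Big|\int q\,d\mu_h-\int q\circ T^{-1}d\mu_h\Big|\le C\tag{2.14}
\end{equation}
whenever $q$ is $1$-Lipschitz for $D$.

After subtracting a constant, $|q|\le\min(M,d/\eps)$. Truncation and smoothing at scale $\eps$ change $q$ by $O(1)$. So we may assume that $q$ is supported in $d\ge C_0\eps$, with $C_0$ large, and that its derivatives of order $j\ge1$ are $O(\eps^{-j})$.

We treat each branch separately and carry $q$ along the successive segments of the ray. The bounds on $q$ are preserved, and our windows never meet a junction. By (2.12) and (2.13), the quantity $h^{-1}\int q|W|^2d\rho$ changes by $O(1)$ along a segment. At an end on the circle, it equals $(4h)^{-1}\int q|b_{g_0}|^2d\rho+O(1)$.

It remains to compare this last integral before and after a reflection. Write
\[
q(\rho)|b_{g_0}|^2=\eps^{-1}\iint q(\rho)\,g_0(y)g_0(y')e^{-ie\cdot(x-x')/h}\psi(x)\overline{\psi(x')}\,ds\,ds'.
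\]
Let $x^*$ be the midpoint of the short arc from $x$ to $x'$. Replace $q(\rho)$ by the value $q(x^*,e)$ on the parallel line through $x^*$. The difference is a function of $(y,y')$ which is bounded in $C^\infty([-2,2]^2)$. Cut it off and expand it in a double Fourier series. The bound on $b_g$ then shows that the replacement costs $O(B^2)$, which is acceptable by (2.9).

After the replacement, $p$ occurs only in $g_0(y)g_0(y')$. Integrating in $p$, we are left with
\[
h^{-1}\iiint q(x^*,e)\,(g_0*g_0)\Big(\frac{e^\perp\cdot(x-x')}\eps\Big)e^{-ie\cdot(x-x')/h}\psi(x)\overline{\psi(x')}\,d\theta\,ds\,ds'.
\]
The chord $x-x'$ is parallel to the tangent at $x^*$. Reflecting $e$ at $x^*$ therefore preserves $e\cdot(x-x')$, $|e^\perp\cdot(x-x')|$ and $d\theta$. So this expression is the same before and after the reflection, and (2.14) follows. $\square$

\bigskip
The definition of $D$ gives
\begin{equation}
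D_j<\min(M,d(X_j)/\eps)\quad\Longrightarrow\quad\dist(X_{j+1},TX_j)\le C\eps D_j.\tag{2.15}
\end{equation}

\subsection{The profiles}

Given numbers $N_h>0$, the \emph{profile} at $\rho$ is the distribution $g\mapsto W_{k_0\otimes g}/N_h$ on $\R$, evaluated at the section. Put $D_y=-i\partial_y$ and $\widehat P(t)=e^{-itD_y^2/2}$. We always carry limits of profiles to the base point by $\widehat P$, so that $(y,D_y)$ corresponds to $(y,\sigma)$.

Let $\pi(z)$ be the phase space translation by $z$, and $U(A)$ the metaplectic operator of a matrix $A$. Put $V\Phi(z)=\langle\Phi,\pi(z)g_1\rangle$, where $g_1$ is $g_0$ carried to the base point. Identities between profiles are understood up to a constant of modulus one and the symmetry $y\mapsto-y$.

\stat{Lemma 6}{Let $\rho_h\in\K_0$ satisfy $B[u](\rho_h)=O(N_h)$ and $B[f](\rho_h)=o(N_h)$. Along a subsequence, the profiles at $\rho_h$ and $T\rho_h$ converge to tempered distributions $\Phi$ and $\Phi'$, and the following hold.
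\begin{itemize}
\item[(i)] If $z_h\to z$, the profile at $\rho_h+\eps z_h$ tends to $\pi(z)^{-1}\Phi$. In particular $|W(\rho_h+\eps z)|/N_h\to|V\Phi(z)|$ locally uniformly. The same holds at $T\rho_h$.
\item[(ii)] If $d(\rho_h)/\eps\to\infty$ and $A(\rho_h)\to A$, then $\Phi'=U(A)\Phi$.
\item[(iii)] If $\rho_h=\rho$ is fixed and $N_h=1$, then $\Phi\in L^2$ and $\Phi'=\mathcal U_\rho\Phi$, where
\begin{equation}
\mathcal U_\rho=\widehat P(t')\widehat R_k\cdots\widehat R_1\widehat P(t),\qquad\widehat R_i=\widehat P(\gamma)e^{-i\kappa_i(y)y^2/\gamma}\widehat P(\gamma).\tag{2.16}
\end{equation}
Here $t,t'>0$. Each $\kappa_i$ is either $1$ or the indicator function of a half-line, and at least one of them is $1$.
\end{itemize}}

Proof.- By (2.11), the functions $W_{k_0\otimes g}(t)/N_h$ converge uniformly on each segment, along a subsequence, to $\Phi_t(g)$, where $\Phi_t$ is uniformly tempered. By (2.10), $2i\partial_t\Phi_t+\partial_y^2\Phi_t=0$. Thus $\Phi_t$ evolves by $\widehat P(t)$.

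Moving the line by $\eps z$ translates and modulates $g$, shifts $t$ by $O(\eps)$, and changes the window otherwise by $O(\eps)$. The last two changes cost $O(\eps^{1/2}B)$. This proves (i).

For (ii) and (iii), we leave the section using $\tilde u$, and then follow the ray in $\Omega$ itself. There (2.10)--(2.12) hold at every reflection, including one at a junction. An outgoing coefficient $b_g$ equals, up to a phase, an incoming coefficient $b_{g_h}$, since both are integrals of $\psi$. If the support of $g$ stays away from the junction, Taylor's formula gives
\[
g_h\to e^{-i\kappa y^2/\gamma}g(-y)\quad\text{in }C_0^\infty,
\]
where $\kappa\in\{0,1\}$ is the curvature. By (2.12), a reflection therefore multiplies the profile by $e^{-i\kappa y^2/\gamma}$ away from the junction. In case (ii) the junctions go to infinity in the variable $y$, which gives the result.

In case (iii), $\Phi_t(y)$ is the weak limit of $\eps^{1/2}e^{-it/h}u(te+(p+\eps y)e^\perp)$. By (2.4) we may replace $u$ here by a sequence bounded in $L^2$. Hence $\Phi_t\in L^2$ on every segment. At a junction, the reflection law holds for $y\ne0$ and both sides are in $L^2$, so it holds on $\R$. Grouping the flights from foot to foot gives (2.16). $\square$

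\bigskip
We now magnify around the random lines $X_j$, with $N_h=|W(X_j)|$. Since $X_j$ has density $h^{-1}|W|^2$, (2.9) gives
\[
\mathbb E\,\frac{B[u](X_j)^2}{|W(X_j)|^2}\le C,\qquad\mathbb E\,\frac{B[f](X_j)^2}{|W(X_j)|^2}\to0.
\]
By (2.11), the profiles are therefore tight in a local Sobolev space of negative order. By Skorokhod's theorem we may assume that, almost surely and for all $j$, the following converge:
\begin{itemize}
\item these two ratios and the profile at $X_j$;
\item $X_j$, $A(X_j)$, $\Theta(X_j)$, $D_j$ and $\mathcal D_j=\sum_{i\ge0}\Lambda^{-i}D_{j+i}$;
\item $d(X_j)/\eps$, and the offset of $X_{j+1}$ from $TX_j$ divided by $\eps$, with infinite limits allowed.
\end{itemize}
The limits form a stationary sequence. The limit profiles $\Phi_j$ are nonzero, because $|V\Phi_j(0)|=1$. The limits $\mathcal D_j^\infty$ of $\mathcal D_j$ are integrable, by Fatou's lemma. By Lemma 4, $\lim X_j\notin O_{3r/4}$.

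\subsection{The junctions}

\stat{Lemma 7}{Almost surely, $d(X_j)/\eps\to\infty$ for all $j$.}

Proof.- Suppose not. By Poincar\'e recurrence there is $n\ge1$ such that, with positive probability, $d(X_j)/\eps$ stays bounded for $j=0$ and $j=n$, and tends to infinity for $0<j<n$.

On this event $d(T^{-1}X_1)\le d(X_0)+\eps D_0$ and $X_1\in\G$. Hence $X_1$ is within $O(\eps)$ of $T(S)$. By (2.15), $X_n$ is within $O(\eps)$ of the image of an arc of $T(S)$ under $n-1$ branches. It is also within $O(\eps)$ of an arc of $S$. There are finitely many such pairs of arcs, and each pair is transversal by (2.6). So there are a fixed line $\rho\in\G$ and a constant $C$ such that $\mu_h(B(\rho,C\eps))\ge c$ along a subsequence.

The hypotheses of Lemma 6 hold with $N_h=1$ at every fixed line of $\G$, by (2.4), (2.7) and the slow variation of $\N$. By (i), the profile $\Phi$ at $\rho$ is nonzero. By (iii), the profile at $T\rho$ has the same $L^2$ norm.

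Since $\|V\Phi\|^2=2\pi\|\Phi\|^2$, every neighborhood of $T\rho$ has $\mu_h$-mass at least $2\pi\|\Phi\|^2-o(1)$. In particular $T\rho\in\G$, and we can repeat the argument. The total mass is one, so $\rho$ is periodic. Then $\Phi$ is an $L^2$ eigenfunction of a product of operators (2.16). This is impossible by Appendix A. $\square$

\bigskip
Let $A_j=\lim A(X_j)$. As these matrices are uniformly positive, at each time $j$ there is a unique direction contracted in the future, and a unique direction contracted in the past. The two directions are uniformly transversal. Choose symplectic coordinates $(z_1,z_2)$ in which the first is $\{z_1=0\}$, the second is $\{z_2=0\}$, and $z_1(v)=1$. In these coordinates
\[
A_j=\operatorname{diag}(\lambda_j,\lambda_j^{-1}),\qquad |\lambda_j\cdots\lambda_{j+n-1}|\approx\|A_{j+n-1}\cdots A_j\|.
\]
Let $F_j$ be the image of $\Phi_j$ under the metaplectic operator of this change of coordinates.

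By Lemmas 6 and 7 and by (2.15), the profile at $X_{j+1}$ normalized by $|W(X_j)|$ tends to a translate of $U(A_j)\Phi_j$. This limit and $\Phi_{j+1}$ are both nonzero, so they are proportional. Hence
\begin{equation}
\operatorname{supp}F_{j+1}=\pm\lambda_j\operatorname{supp}F_j+\xi_j,\qquad|\xi_j|\le C\lim D_j.\tag{2.17}
\end{equation}

\subsection{The gaps}

\stat{Lemma 8}{Fix $L$, $\eta$ and $N$. Let $E$ be the set of points at distance less than $c_1\eta L\eps/2$ from an $(L\eps,\eta,N)$-marked point. Then
\[
\limsup_{h\to0}\mu_h(E)\le\mathbb P(\mathcal D_0^\infty\ge c\eta L)+C_\eta/N.
\]}

Proof.- Put $\ell=L\eps$. By (2.5), the time $n$ in the definition of a marked point is at most $n_h=C|\log h|$. Let $\mathcal B_m$ be the event that
\[
X_m\in E,\quad\mathcal D_m<c\eta L,\quad\text{and}\quad D_j<M,\ X_j\notin O_{3r/4}\ \text{ for }m\le j\le m+n_h.
\]
The last two conditions fail with probability at most $(n_h+1)(C/M+\mu_h(O_{3r/4}))$, which tends to zero. So it suffices to show that $\mathbb P(\mathcal B_0)\le C_\eta/N$.

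On $\mathcal B_m$, we apply (2.15) and Lemma 1 inductively. They show that $X_{m+j}$ follows the orbit of the marked point up to time $n$. This rules out (a). Put $J(m,j)=\|A(X_{j-1})\cdots A(X_m)\|$. By (b), there is a time $t=t(m)\in[m,m+n_h]$ such that
\[
d(X_t)\le C\eta^{-1}\ell J(m,t),\qquad d(X_j)\ge c\eta\ell J(m,j)\quad\text{for }m\le j<t+N.
\]

Suppose that $\mathcal B_{m'}$ also occurs, with $m'>m$ and $t'=t(m')<t(m)+N$. Comparing the two bounds at time $t'$ gives $J(m,t')\le C\eta^{-2}J(m',t')$. By (2.5), this forces $m'-m\le C_\eta$.

Thus indices $m$ more than $C_\eta$ apart have times $t(m)$ at least $N$ apart. The number of $m\in[1,m_1]$ for which $\mathcal B_m$ occurs is therefore at most $C_\eta(1+(m_1+n_h)/N)$. Take expectations, divide by $m_1$, and let $m_1\to\infty$. $\square$

\stat{Proposition 9}{Almost surely, $F_0$ vanishes on some open interval, and so does its Fourier transform.}

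Proof.- Suppose that $\operatorname{supp}F_0=\R$ with positive probability. By countable additivity we can fix the following: a number $\eta$; a finite cover of $[-1,1]$ by open intervals $I_i$ of length $c_2\eta$, with $c_2$ a small constant; functions $\varphi_i\in C_0^\infty(I_i)$; a number $\delta>0$; and an event $\mathcal A$ of positive probability. They are chosen so that, on $\mathcal A$,
\begin{itemize}
\item Lemma 3 holds for $X_0$ with this $\eta$;
\item $F_0$ lies in a fixed bounded subset of $\mathcal S'$;
\item $|\langle F_0,\varphi_i\rangle|\ge\delta$ for all $i$.
\end{itemize}
Constants may now depend on these choices, but not on the large parameters $L$ and $N$.

Let $k=k(\rho)$ be the first time at which $J_k(\rho)\ge L$. Then $J_k\approx L$ and $k\le C\log L$. Call $\rho$ \emph{good} if $T^j\rho\notin O_{2r/3}$ and $d(T^j\rho)\ge C_L\eps$ for $0\le j\le C\log L$, where $C_L$ is sufficiently large. By Lemma 7 and (2.15), almost surely $X_0$ is good for small $h$.

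Suppose that $\rho$ is good and $x=\rho+\eps tv$ is $(\eps,\eta,N)$-marked. Then the time $n$ in (a), or $n-N$ in (b), exceeds $k$. By (2.5), $T^kx$ is $(L\eps,c\eta,N)$-marked. Let $E$ be the set of Lemma 8 for these parameters.

Put $v_k=DT^k(\rho)v$ and $v'=(1,-1)$. For good $\rho$, define
\[
Z(\rho)=L\int_{|s|\le2}\int_{|s'|\le L}(1_E|W|^2)\big(T^k\rho+\eps(sv_k+s'v')\big)\frac{ds'\,ds}{1+s'^2}.
\]
For fixed $s$, $s'$ and $k$, the map from $\rho$ to the point in the integrand is injective and has Jacobian $1+o(1)$. Since $J_k\approx L$, (2.5) shows that a given point is reached for boundedly many $k$ only. Hence
\begin{equation}
\mathbb E\,\frac{(1_{\rm good}Z)(X_0)}{|W(X_0)|^2}\le h^{-1}\int_{\rm good}Z\,d\rho\le CL\,\mu_h(E).\tag{2.18}
\end{equation}

We claim that on $\mathcal A$, for large $L$,
\begin{equation}
\liminf_{h\to0}Z(X_0)/|W(X_0)|^2\ge c.\tag{2.19}
\end{equation}
Fix a sample. We may pass to a subsequence along which $k$ is constant and the parameter of the marked point tends to some $t\in I_i$. By Lemma 6, the profile at $T^kX_0$, normalized by $|W(X_0)|$, tends to $\Phi=U(A_{k-1}\cdots A_0)\Phi_0$.

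Transport $\varphi_i$ in the same way, to a function $\varphi$ with $|\langle\Phi,\varphi\rangle|\ge\delta$. In the coordinates of time $k$, it is the unitary dilation of $\varphi_i$ by $J=\lambda_0\cdots\lambda_{k-1}$, where $|J|\approx L$. Therefore, for every $m$,
\[
|V\varphi(z)|\le C_mL^{-1/2}\big(1+\dist(z_1,JI_i)+|z_2|\big)^{-m}.
\]
We use the inversion formula $\langle\Phi,\varphi\rangle=(2\pi)^{-1}\int V\Phi\,\overline{V\varphi}\,dz$. Let $Q$ be the ball of center $(Jt,0)$ and radius $c_3\eta L$, where $c_2\ll c_3\ll c_1$. The integral outside $Q$ is $O(L^{-1})$, because $V\Phi$ is bounded by a fixed polynomial in $L$ and $|z|$. The Cauchy--Schwarz inequality on $Q$ then gives
\[
\delta^2\le C\int_Q\frac{|V\Phi(z)|^2}{1+z_2^2}\,dz .
\]
In these coordinates $v_k\to(J,O(1/L))$. So the image of the marked point is within $O(\eps)$ of $T^kX_0+\eps(Jt,0)$, and $T^kX_0+\eps Q\subset E$ for small $h$. Now (2.19) follows from Lemma 6(i).

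Combining (2.18), (2.19), Fatou's lemma and Lemma 8, we get
\[
c\,\mathbb P(\mathcal A)\le L\,\mathbb P(\mathcal D_0^\infty\ge cL)+CL/N.
\]
Let $N\to\infty$ and then $L\to\infty$. The right side tends to zero because $\mathcal D_0^\infty$ is integrable. This contradiction proves the first assertion.

By Lemma 7 and (2.15), $A_j=\lim A(T^jX_0)$ for all $j\in\mathbb Z$. So the law of $F_0$ depends only on the sequence $u$, and not on the chain. Apply the first assertion to $\bar u$, which also satisfies (2.1). This reverses the lines, conjugates the profiles, and exchanges the two contracted directions. The roles of $z_1$ and $z_2$ are thereby exchanged, and we obtain the assertion on the Fourier transform. $\square$

\subsection{The end of the proof of Theorem 2}

Consider the event that $\mathcal D_j^\infty\le R$ and that $F_j$ vanishes on a subinterval of $[-R,R]$ of length $1/R$. By Proposition 9, it has positive probability for large $R$. By stationarity, with positive probability it occurs for infinitely many $j=-n<0$.

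For such an $n$, put $L_n=|\lambda_{-n}\cdots\lambda_{-1}|$. Iterating (2.17) gives
\[
\operatorname{supp}F_0=\pm L_n(\operatorname{supp}F_{-n}+\tau_n),\qquad|\tau_n|\le C\mathcal D_{-n}^\infty\le CR.
\]
So $F_0$ vanishes on an interval of length $L_n/R$ inside $[-CRL_n,CRL_n]$, and $L_n\to\infty$. Its Fourier transform also vanishes on an interval. By Appendix B, $F_0=0$, whereas $\Phi_0\ne0$. Thus (2.1) is impossible, and Theorem 2 is proved.

\section{Proof of the main result}

Let $\lambda\ge2$, and let $u\in H^2\cap H_0^1$ solve $(-\Delta-\lambda^2+i\lambda\alpha)u=g$. Pairing with $u$ and taking imaginary parts gives $\lambda\|\sqrt\alpha\,u\|^2\le\|g\|\|u\|$. By Theorem 2,
\[
\|u\|\le C\log\lambda\,\big(\|g\|+\lambda\|\sqrt\alpha\,u\|\big)\le C\log\lambda\,\big(\|g\|+(\lambda\|g\|\|u\|)^{1/2}\big).
\]
It follows that $\|u\|\le C\lambda(\log\lambda)^2\|g\|$. Negative $\lambda$ are treated by conjugation.

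Let $\mathbf A$ be the generator of (1.1) on $H_0^1\times L^2$. It has compact resolvent, and by unique continuation it has no imaginary eigenvalue. The standard passage from the stationary operator to $\mathbf A$ costs one power of $\lambda$ (see \cite[Section 4]{AL}). Therefore
\[\|(i\lambda-\mathbf A)^{-1}\|\le m(|\lambda|),\qquad m(s)=C(2+s)^2\log^2(2+s).
\]

We use the following theorem \cite[Theorem 3.2]{RSS}. If a bounded semigroup on a Hilbert space satisfies such a bound, with $m$ continuous, increasing and of positive increase, then $\|e^{t\mathbf A}\mathbf A^{-1}\|=O(1/m^{-1}(t))$. Our $m$ is regularly varying of index $2$, so it has positive increase. Since $m^{-1}(t)\approx\sqrt t/\log t$, we obtain (1.2).

Finally, consider the cylinder $\Omega\times(0,1)$. By Theorem 2, compactness and coercivity, for every real $z\le\lambda^2$ we have
\[
\|u\|\le C\log\lambda\,\|(\Delta+z)u\|+C\lambda\sqrt{\log\lambda}\,\|u\|_{L^2(\omega)}.
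\]
Expanding in a sine series in $x_3$ gives the same estimate in the cylinder, with $z=\lambda^2$. The argument above then applies without change.

\section{Appendix A}

\stat{Lemma}{A finite product $\mathcal U$ of operators of the form $(2.16)$, and possibly of symmetries $y\mapsto-y$, has no eigenfunction in $L^2(\R)$.}

Proof.- Let $\Phi$ be an eigenfunction. We first show that $y\Phi$ and $D_y\Phi$ are in $L^2$. Let $V$ be the transform of Section 2.6 with the window $g_0$, normalized to be an isometry.

Each elementary factor $\mathcal U_0$ of $\mathcal U$ has an associated bi-Lipschitz map $\Psi_0$ of the plane. For $\widehat P(t)$ it is $P(t)$, and for $e^{-i\kappa y^2/\gamma}$ it is $(y,\sigma)\mapsto(y,\sigma-2\kappa(y)y/\gamma)$. We have
\[
|\langle\mathcal U_0\pi(z)g_0,\pi(z')g_0\rangle|\le C(1+|z'-\Psi_0z|)^{-3}.
\]
For the multiplication operator this follows from three integrations by parts, because the second derivative of the phase has bounded variation. In that case the left side also vanishes unless the first coordinates of $z$ and $z'$ differ by at most $2$. For $\widehat P(t)$ the decay is rapid.

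Let $\Psi$ be the composition of the maps $\Psi_0$. Apply Schur's test to each factor. For any set $E$, with $E'$ the $R$-neighborhood of $\Psi(E)$, we obtain
\[
\|V\Phi\|_{L^2(E)}\le\|V\mathcal U\Phi\|_{L^2(E')}+CR^{-2}\|\Phi\|.
\]

On each sector of linearity, $\Psi$ is a matrix with positive entries, up to sign. After replacing $\mathcal U$ by a power, we may assume that $\Psi$ sends the cone $\{y\sigma\ge0\}$ strictly inside itself and expands it by a factor at least $4$. Let $e(R)$ be the $L^2$ norm of $V\Phi$ on $\{y\sigma\ge0,\ |z|\ge R\}$. Then
\[
e(R)\le e(2R)+CR^{-2}.
\]
Since $e(R)\to0$ as $R\to\infty$, we get $e(R)\le CR^{-2}$. The cone $\{y\sigma\le0\}$ is treated in the same way using $\mathcal U^{-1}$. Hence $|z|V\Phi\in L^2$, which means that $y\Phi,D_y\Phi\in L^2$.

Every factor preserves this property, so we can follow the quantity $Q(\Phi)=\operatorname{Re}\langle y\Phi,D_y\Phi\rangle$ through the product. The operator $\widehat P(t)$ increases $Q$ by $t\|D_y\Phi\|^2$. For $\widehat R_i$, put $\phi=\widehat P(\gamma)\Phi$. Since $\kappa^2=\kappa$, the increase is
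\[
\gamma\|D_y\phi\|^2-\frac2\gamma\|\kappa y\phi\|^2+\gamma\Big\|\Big(D_y-\frac{2\kappa y}\gamma\Big)\phi\Big\|^2=2\gamma\Big\|\Big(D_y-\frac{\kappa y}\gamma\Big)\phi\Big\|^2\ge0.
\]
But $Q(\mathcal U\Phi)=Q(\Phi)$, so all the increments vanish. The first one gives $D_y\Phi=0$, and hence $\Phi=0$. $\square$

\section{Appendix B}

\stat{Lemma}{Let $F\in\mathcal S'(\R)$ vanish on intervals $I_n$ with $|I_n|\to\infty$ and $\dist(0,I_n)\le C|I_n|$. If $\widehat F$ vanishes on an open interval, then $F=0$.}

Proof.- Beurling's gap theorem \cite[Chapter VII, A.2]{K} reads as follows. Let a finite complex measure vanish on intervals $(a_n,b_n)$, with $0<a_1<b_1<a_2<\cdots$ and $\sum((b_n-a_n)/a_n)^2=\infty$. If its Fourier transform vanishes on an interval, then the measure is zero.

After shrinking the $I_n$, taking a subsequence and possibly reflecting $\R$, we may assume that the $I_n$ are of this kind, with $b_n-a_n\approx a_n$. Let $\varphi\in C_0^\infty(-1,1)$, and let $\phi$ be a Schwartz function whose spectrum is sufficiently small. The function $\phi\,(F*\varphi)$ is integrable and vanishes on each $(a_n+1,b_n-1)$. Its Fourier transform vanishes on an interval. It is therefore zero. As $\varphi$ and $\phi$ are arbitrary, $F=0$. $\square$

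\end{document}
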